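\documentclass[reqno]{amsart}
\usepackage{amssymb}

\let\eps=\varepsilon
\let\phi=\varphi
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\conj{\overline}
\def\p{\partial}
\def\dbar{\bar\partial}
\renewcommand{\Im}{\mathop{\mathrm{Im}}\nolimits}
\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}
\newcommand{\id}{\mathop{\mathrm{id}}\nolimits}
\newcommand{\supp}{\mathop{\mathrm{supp}}\nolimits}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\pt}[1]{\par\medskip\noindent{\bf #1.}\ }

\newtheorem*{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title{A sharp asymptotic form of the Cheng conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that a smoothly bounded strictly pseudoconvex domain in $\C^n$, $n\ge2$, is biholomorphic to the ball as soon as the scalar curvature of its Bergman metric approaches its boundary value faster than the $(n+2)$-nd power of the distance to the boundary. The exponent is optimal, and all possible rates of convergence are determined. The method also applies to normal Stein spaces.
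\end{abstract}

\maketitle

The note of Nemirovski and Shafikov~\cite{NS} connects two conjectures on the Bergman kernel. Ramadanov's conjecture starts from boundary asymptotics, and its conclusion is local. Cheng's conjecture starts from an identity on the whole domain, and concludes that the domain is the ball. Here we prove, in every dimension, that Cheng's conclusion already follows from a boundary condition of finite order, and we find the exact order.

\pt{1}
Throughout, $\Omega$ is a relatively compact domain in a normal Stein space $X$ of dimension $n\ge2$, and $M=\p\Omega$ is a smooth strictly pseudoconvex hypersurface in the regular part of~$X$. The main case is $X=\C^n$. The singular set of $\Omega$ is finite, and $M$ is connected by the Hartogs theorem. After shrinking $X$ we regard it as a closed subvariety of some~$\C^N$. We write $\delta$ for the distance to~$M$.

Let $A^2(\Omega)$ be the space of square-integrable holomorphic $n$-forms on the regular part of~$\Omega$. In local coordinates, the coefficients $\phi_j$ of an orthonormal basis give the {\it Bergman kernel\/} $K=\sum|\phi_j|^2$. The {\it Bergman metric\/} and its scalar curvature are
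$$
g_{i\bar\jmath}=\p_i\p_{\bar\jmath}\log K,\qquad
R=-g^{i\bar\jmath}\,\p_i\p_{\bar\jmath}\log\det g .
$$
For the unit ball $B\subset\C^n$ we have $R\equiv-n$, and the two-point kernel is
$$
K_B(y,z)=c_0\,(1-y\cdot\bar z)^{-(n+1)},\qquad c_0=n!/\pi^n .
$$

\pt{2}
Near a point of $M$, the kernel $K$ differs by a smooth function from the kernel of a small strictly pseudoconvex domain in $\C^n$ with the same piece of boundary \cite[Prop.~3.1]{HL}. It therefore has Fefferman's expansion~\cite{Fe}
\begin{equation}\label{Feff}
K=c_0\bigl(\phi\, r^{-(n+1)}+\psi\log r\bigr),
\end{equation}
where $r>0$ is a defining function and $\phi,\psi$ are smooth up to~$M$. It follows that $R\to-n$ at the boundary (see~\cite{Kl,En}).

A point of $M$ is {\it umbilic\/} if the Chern--Moser tensor (the Cartan tensor for $n=2$) vanishes there. All points are umbilic if and only if $M$ is {\it spherical}, that is, locally CR equivalent to $S=\p B$. The Ramadanov conjecture~\cite{Ra} predicts that $M$ is spherical if $\psi=O(r^\infty)$. Locally determined terms such as $\psi$ cannot single out the ball. Indeed, the Burns--Shnider domain~\cite{BS}
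\begin{equation}\label{BS}
\bigl\{(z',z_n)\in\C^n:\ |z'|^2<\cos\log|z_n|,\ \ e^{-\pi/2}<|z_n|<e^{\pi/2}\bigr\}
\end{equation}
has smooth spherical boundary and is not simply connected.

\pt{3}
The Cheng conjecture states that a smoothly bounded strictly pseudoconvex domain in $\C^n$ with K\"ahler--Einstein Bergman metric is biholomorphic to~$B$. It was proved in~\cite{FW,NS} for $n=2$ and by Huang and Xiao~\cite{HX1} for all~$n$. Huang and Li~\cite{HL} extended it to Stein manifolds, and Sha~\cite{Sha} to Bergman metrics of constant scalar curvature. These proofs end with the uniqueness of the complete K\"ahler--Einstein metric and the theorem of Lu Qi-Keng, so they need an exact identity in the interior. No such identity is assumed below.

Let $\Z_m$ denote the group of $m$-th roots of unity, acting on $B$ by multiplication.

\begin{thm}
Suppose that $\Omega$ is a manifold or, more generally, that it is not biholomorphic to $B/\Z_m$ with $m\ge2$. Then exactly one of the following holds.
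\begin{itemize}
\item[(i)] $M$ is not spherical. The function $(R+n)/\delta^2$ if $n\ge3$, or $(R+2)/(\delta^4\log\delta)$ if $n=2$, extends continuously to $M$, and its zeros on $M$ are exactly the umbilic points.
\item[(ii)] $M$ is spherical and $\Omega$ is not biholomorphic to~$B$. The function $(R+n)/\delta^{n+2}$ extends continuously to $M$ and is non-zero on a dense open subset of~$M$.
\item[(iii)] $\Omega$ is biholomorphic to $B$, and $R\equiv-n$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor1}
A smoothly bounded strictly pseudoconvex domain in $\C^n$, or in a Stein manifold of dimension $n\ge2$, is biholomorphic to the ball if and only if
$$
R+n=o(\delta^{\,n+2})\quad\text{as }\delta\to0 .
$$
If the boundary is real analytic, it suffices to require this on a non-empty open piece of the boundary. In no dimension can $o$ be replaced by~$O$.
\end{cor}

In particular, a Bergman metric that is Einstein up to an error $o(\delta^{n+2})$ is the metric of the ball. As a by-product we obtain the conjecture of Huang and Xiao~\cite{HX2} on singular spaces, under a weaker curvature assumption.

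\begin{cor}\label{cor2}
The Bergman metric of $\Omega$ has constant scalar curvature if and only if $\Omega$ is biholomorphic to the ball.
\end{cor}

\begin{rem}
The substance of the theorem is the non-vanishing in~(ii). The coefficient there is a global invariant, as one sees by comparing~\eqref{BS} with the ball. Part~(i) is a local consequence of expansions due to Christoffers and Graham. Computations of that kind appear in~\cite{En} and in the papers of Li and Liu~\cite{LL} and Ebenfelt and Ganguly~\cite{EG}, who deduce the Einstein condition from constant scalar curvature. For the Einstein condition on weakly pseudoconvex domains see~\cite{SX,HHL}.

Among singular spaces, finite ball quotients were treated, under the Einstein assumption, by Ebenfelt, Xiao and Xu~\cite{EXX}, Ganguly and Sinha~\cite{GSi}, and in full by Ganguly and Sahi~\cite{GSa}. There the kernel is an explicit rational function. The idea of detecting a pole at the intersection of two polar hypersurfaces, and the role of $\gamma^2$ in Lemma~\ref{pole}, are found in~\cite{GSa}. To use this idea in general we have to continue the kernel to the outside of $\Omega$ (Lemma~\ref{cont}) and to produce such an intersection within the region of continuation (Lemma~\ref{cross}). The latter argument is modelled on Fried's half-space method for similarity manifolds~\cite{Fr}, which Miner~\cite{Mi} applied to spherical CR manifolds.
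\end{rem}

\pt{4}
We start with the local part. Let $K=K^0e^f$, where the metric $g^0=\p\dbar\log K^0$ satisfies $\det g^0=CK^0$ with $C=(n+1)^n/c_0$. Put
$$
u:=\log\frac{\det g}{CK}=\log\det\bigl(I+(g^0)^{-1}\p\dbar f\bigr)-f .
$$
Then $R+n=-\Delta_gu$, where $\Delta_g=g^{i\bar\jmath}\p_i\p_{\bar\jmath}$. Write $\Delta$ for the Laplacian of~$g^0$. If $f$ and its covariant derivatives up to order four are $O(r^k)$ with $k>0$, then
\begin{equation}\label{lin}
R+n=-\Delta(\Delta-1)f+O(r^{2k}).
\end{equation}
The same holds if the equation for $K^0$ is only satisfied to infinite order at~$M$.

\begin{lem}\label{local}
The function in\/ {\rm(i)} extends continuously to $M$ and vanishes there exactly at the umbilic points.
\end{lem}

\begin{proof}
Take for $r$ a Fefferman defining function. By~\cite{Gr2} there is a function
$$
\sigma\sim r\sum_{j\ge0}\eta_j\,(r^{n+1}\log r)^j,\qquad \eta_j\in C^\infty,\quad \eta_0=1+O(r^{n+1}),
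$$
such that $K^0=c_0\sigma^{-(n+1)}$ solves the above equation to infinite order. The coefficients in~\eqref{Feff} satisfy
\begin{align*}
&\phi=1+b\,r^2+O(r^3)&&\text{if } n\ge3,\\
&\phi=1+O(r^3),\quad \psi=-3\eta_1+b\,r+O(r^2)&&\text{if } n=2,
\end{align*}
where $b$ is smooth and $b|_M$ is a non-zero universal constant times the squared norm of the Chern--Moser or Cartan tensor. See \cite{Chr,Gr1} and \cite[Prop.~2.1]{HX1} for $n\ge3$, and \cite{Gr1,HKN} for $n=2$. Consequently
$$
f=b\,r^2+O(r^3)\quad(n\ge3),\qquad f=a\,r^3+b\,r^4\log r+O(r^5\log r)\quad(n=2),
$$
with $a$ smooth. All terms have expansions in powers of $r$ and $\log r$, and covariant differentiation does not lower their order. For smooth $a$ we have the usual indicial formulas (see~\cite{LM})
\begin{equation}\label{ind}
\begin{aligned}
\Delta(ar^k)&=\tfrac{k(k-n)}{n+1}\,ar^k+O(r^{k+1}),\\
\Delta(ar^k\log r)&=\tfrac{k(k-n)}{n+1}\,ar^k\log r+O(r^{k}).
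\end{aligned}
\end{equation}
Now \eqref{lin} gives $R+n=-6(n-1)(n-2)(n+1)^{-2}\,b\,r^2+O(r^3)$ for $n\ge3$. For $n=2$ we have $(\Delta-1)(ar^3)=O(r^4)$, so $R+2=-\frac{40}{9}\,b\,r^4\log r+O(r^4)$.
\end{proof}

\pt{5}
In paragraphs 5--9 the boundary $M$ is assumed to be spherical. Let $G=\mathrm{PU}(n,1)$ be the automorphism group of~$B$. It acts on $\conj B$ by projective maps and preserves convexity of subsets of~$\conj B$.

A {\it patch\/} is a continuous map $\Phi:U\to\conj\Omega$, defined on a convex relatively open set $U\subset\conj B$ that meets $S$, with the following properties: $\Phi$ is holomorphic on $U\cap B$, $\Phi^{-1}(M)=U\cap S$, and near each point of $U\cap S$ the map $\Phi$ is a local diffeomorphism of manifolds with boundary. By Lewy's extension theorem, every point of $M$ lies in the image of a patch. If $\Phi$ is a patch, so is $\Phi\circ\gamma$ for $\gamma\in G$.

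Two patches {\it match\/} if they agree on a non-empty open set. By convexity they then agree on the whole intersection of their domains. The Poincar\'e--Alexander theorem~\cite{Al} gives the following property.
\begin{itemize}
\item[($*$)] If $\Phi_1(x_1)=\Phi_2(x_2)\in M$, there is a unique $\gamma\in G$ such that $\gamma x_1=x_2$ and $\Phi_2\circ\gamma=\Phi_1$ near~$x_1$.
\end{itemize}

We identify $n$-forms on $B$ with functions. For $z\in U\cap B$ define $k_z\in A^2(\Omega)$ by $\langle\alpha,k_z\rangle=(\Phi^*\alpha)(z)$. Then $k(y,z):=(\Phi^*k_z)(y)$ is the pull-back of the two-point Bergman kernel of~$\Omega$. Holomorphic or meromorphic dependence on $(y,z)$ will always refer to the variables $y$ and $s:=\bar z$.

\pt{6}
We now continue $k$ to points $z$ outside the ball. Put $\xi=(0,\dots,0,1)$ and
$$
\Pi_0=\{\zeta_n=\tfrac12\},\qquad Q_0=\{\zeta\in\conj B:\zeta_n\in[\tfrac12,1]\},\qquad I=\{t\xi:1\le t\le2\}.
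$$
As $z$ runs through $I$, the polar hyperplane of $K_B(\cdot,z)$ sweeps out $Q_0$ and ends at~$\Pi_0$. Let $D_\eps=\{\zeta\in\conj B:\dist(\zeta_n,[\frac12,1])<\eps\}$.

\begin{lem}\label{cont}
Let $\Phi:U\to\conj\Omega$ be a patch with $Q_0\subset U$. There are $\eps>0$ with $D_\eps\subset U$, a finite set $\Xi\subset D_\eps\cap B$, and a convex neighbourhood $W$ of $I$ in $\C^n$ such that $k$ extends meromorphically to $((D_\eps\cap B)\setminus\Xi)\times W$.

More precisely, let $x\in D_\eps\setminus\Xi$. There are finitely many points $x=x_1,\dots,x_p$ of $D_\eps$ with $\Phi(x_j)=\Phi(x)$, and $\Phi$ is a local diffeomorphism at each of them. Let $\gamma_1=\id,\gamma_2,\dots,\gamma_p$ be the germs at $x$ with $\gamma_jx=x_j$ and $\Phi\circ\gamma_j=\Phi$. Then $x$ has a neighbourhood $O$ such that
\begin{equation}\label{sheets}
k(y,z)-\sum_{j=1}^pK_B(\gamma_jy,z)\det\gamma_j'(y)
\end{equation}
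extends holomorphically to $(O\cap B)\times W$.
\end{lem}

\begin{proof}
{\it Step 1.} Fix $\eps_0$ with $D_{\eps_0}\subset U$. Let $\Xi'\subset D_{\eps_0}$ consist of the critical points of $\Phi$ and the preimages of singular points. This is a closed analytic set disjoint from~$S$. The coordinate $\zeta_n$ maps it properly, with finite fibres, to a convex planar domain. The image is analytic and omits all points close to~$1$, so it is discrete. Hence $\Xi'$ is discrete. The critical set of a map between $n$-dimensional manifolds is empty or a hypersurface, so $\Xi'$ is exactly the preimage of the singular set. The fibres of $\Phi$ in $D_{\eps_0}$ are discrete, so $\Phi$ is locally finite there and has bounded multiplicity on compact subsets.

Choose $\eps<\eps_0/3$ so small that the finite set $\Xi=\Xi'\cap D_{3\eps}$ lies in~$Q_0$. Let $\chi=\chi(\zeta_n)$ be a smooth function with compact support in $D_{2\eps}$ that equals $1$ on~$D_\eps$. Choose $W$ so thin that $W\cap B\subset D_\eps$ and, for some $c>0$ and all $z=(z',z_n)\in W$, the poles of $K_B(\cdot,z)$ in $\conj B$ lie in $D_{\eps/2}$ and
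\begin{equation}\label{thin}
|z_n-t|\ge c,\quad |1-z_n\bar t|\ge c,\quad |z'|\le c/2\qquad(t\in\supp d\chi,\ |t|\le1).
\end{equation}

{\it Step 2.} Let $F$ be holomorphic and square-integrable on $D_{2\eps}\cap B$, and let $P_B$ be the Bergman projection of the ball. We claim that for $z\in W\cap B$
\begin{equation}\label{refl}
F(z)-P_B(\chi F)(z)=\Lambda_zF:=\frac1\pi\int_{|t|<1}\frac{\p\chi}{\p\bar t}\;\frac{q^n\,F(qz',t)}{z_n-t}\,dA(t),
\end{equation}
where $q=(1-|t|^2)/(1-z_n\bar t)$.

First consider $\Lambda_z$ for arbitrary $z\in W$. By~\eqref{thin}, $|qz'|\le\frac12(1-|t|^2)^{1/2}$. The mean value inequality in the slice $\{\zeta_n=t\}$ therefore bounds $|q^nF(qz',t)|^2$ by a constant times the integral of $|F|^2$ over the slice. So $\Lambda_z$ is a bounded functional that depends holomorphically on $z\in W$.

By continuity, it is enough to check \eqref{refl} for $F=h(\zeta_n)\zeta'^{\,\beta}$ with a multi-index~$\beta$. On functions of this shape $P_B$ acts as the Bergman projection of the disc with weight $(1-|t|^2)^l$, where $l=|\beta|+n-1$:
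$$
P_B(\chi F)(z)=z'^{\,\beta}\,\frac{l+1}\pi\int_{|t|<1}\frac{\chi h\,q^l}{(1-z_n\bar t)^2}\,dA(t).
$$
Since $\p q/\p\bar t=(z_n-t)/(1-z_n\bar t)^2$ and $q=1$ at $t=z_n$, formula \eqref{refl} is the Cauchy--Pompeiu formula for $\chi hq^{l+1}$. The boundary term tends to zero along a sequence of circles because $\chi h\,(1-|t|^2)^l$ is integrable.

{\it Step 3.} As the multiplicity is bounded, $\Phi^*$ and the push-forward $\Phi_*$ are mutually adjoint bounded operators between square-integrable $(n,0)$-forms on $\Omega$ and on $D_{2\eps}$. For $z\in W\cap B$ put $u_z=\Phi_*(\chi K_B(\cdot,z))$. For $z\in W$ define $r_z\in A^2(\Omega)$ by $\langle\alpha,r_z\rangle=\Lambda_z(\Phi^*\alpha)$. Formula \eqref{refl} says that
$$
Pu_z=k_z-r_z\qquad(z\in W\cap B),
$$
where $P$ is the Bergman projection of~$\Omega$.

The form $\dbar u_z=\Phi_*(K_B(\cdot,z)\,\dbar\chi)$ is supported away from the singular points. So $u_z$, being square-integrable, is smooth up to the boundary on a resolution of~$\Omega$. Kohn's solution of the $\dbar$-Neumann problem on this strictly pseudoconvex manifold~\cite{FK} provides an $L^2$-bounded operator $T$ with $u_z-Pu_z=T\dbar u_z$. Thus
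$$
k_z=u_z+e_z,\qquad e_z:=r_z-T\Phi_*\bigl(K_B(\cdot,z)\,\dbar\chi\bigr).
$$
The form $e_z$ is defined for all $z\in W$, and $z\mapsto e_z$ is an antiholomorphic map to~$L^2$.

Near $x$, the function $\Phi^*u_z$ is the sum of the terms $\chi(\gamma y)K_B(\gamma y,z)\det\gamma'(y)$ over the branches $\gamma$ of $\Phi^{-1}\circ\Phi$ with $\gamma x\in\supp\chi$. The branches with $\gamma x\in D_\eps$ give the sum in~\eqref{sheets}. The other terms have no poles for $y$ near $x$ and $z\in W$. Hence \eqref{sheets} extends to an antiholomorphic map $W\to L^2(O\cap B)$. Its values for $z\in W\cap B$ lie in the closed subspace of holomorphic functions, and so all its values do.
\end{proof}

\pt{7}
For a patch $\Phi$ put $E=(k-K_B)/c_0$ and $\rho=1-y\cdot s$. Introduce the operator
$$
L=\sum_{i,j}(\delta_{ij}-y_is_j)\frac{\p^2}{\p y_i\p s_j}-(n+1)\sum_i\Bigl(y_i\frac\p{\p y_i}+s_i\frac\p{\p s_i}\Bigr)-(n+1)^2 .
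$$

\begin{lem}\label{mass}
The function $E$ extends holomorphically to a neighbourhood of $(x,x)$ for each $x\in U\cap S$. Near $x$ we have
\begin{equation}\label{expansion}
(R+n)\circ\Phi=-\frac{2(n+2)}{(n+1)^2}\,\rho^{n+2}\,LE+O(\rho^{n+3}),
\end{equation}
where the right-hand side is evaluated at $z=y$. Consequently $(R+n)/\delta^{n+2}$ has a continuous boundary value $\mu$ on $M$, which either vanishes identically or is non-zero on a dense open set.
\end{lem}

\begin{proof}
Composing $\Phi$ with an element of $G$, we may assume that $x=\xi$ and $Q_0\subset U$. Apply Lemma~\ref{cont} at~$\xi$. The points $x_j$ with $j\ge2$ lie on $S\setminus\{\xi\}$, so the corresponding terms in \eqref{sheets} are regular near $(\xi,\xi)$. Hence $E$ is holomorphic on $(O\cap B)\times O$ for a small ball $O$ about~$\xi$. By Hermitian symmetry it is also holomorphic on $O\times(O\cap B)$.

Let $\tau>0$ be small. The Taylor series of $E$ at $y=z=(1-\tau)\xi$ converges on products of polydiscs of radii $(c_1\tau,c_2)$ and $(c_2,c_1\tau)$, with $c_1,c_2$ independent of~$\tau$. By logarithmic convexity it converges for the radii $(\sqrt{c_1c_2\tau},\sqrt{c_1c_2\tau})$. For small $\tau$ this polydisc contains $(\xi,\xi)$.

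The Laplacian of the ball is $\Delta=\frac{\rho}{n+1}\sum(\delta_{ij}-y_is_j)\,\p_{y_i}\p_{s_j}$. Direct differentiation gives
$$
(n+1)(\Delta-1)(\rho^{n+1}E)=\r^{}\rho^{n+2}LE .
$$
Now apply \eqref{lin} with $K^0=K_B$ and $f=\log(1+\rho^{n+1}E)$, and then~\eqref{ind}. This proves~\eqref{expansion}. In each patch, $\mu$ is thus a nowhere zero multiple of a real analytic function on~$S$. The last assertion follows because $M$ is connected.
\end{proof}

\pt{8}
A {\it crossing\/} consists of a patch $\Phi:U\to\conj\Omega$ with $Q_0\subset U$, a point $x\in S$ and an element $\gamma\in G$ such that
$$
x\in\Pi_0,\qquad \gamma x\in\Pi_0,\qquad \gamma^2x\notin\Pi_0,\qquad \Phi\circ\gamma=\Phi\ \text{ near }x .
$$
Note that $\gamma x\ne x$, and that $x,\gamma x,\gamma^2x$ are not collinear.

\begin{lem}\label{pole}
If there is a crossing, then $\mu\not\equiv0$.
\end{lem}

\begin{proof}
Assume that $\mu\equiv0$. Then $LE$ vanishes on the diagonal of $S\times S$ near $(\xi,\xi)$. This diagonal is a maximal totally real submanifold of the complex hypersurface $\Sigma=\{y\cdot s=1\}$. So $LE=0$ on $\Sigma$ near $(\xi,\xi)$.

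By Lemma~\ref{cont}, $E$ is meromorphic on $((D_\eps\cap B)\setminus\Xi)\times W$. Locally its poles lie on the hypersurfaces $\{(\gamma_jy)\cdot s=1\}$ with $j\ge2$. None of these contains an open piece of $\Sigma$, since $\gamma_jy\ne y$. So $LE$ restricts to a meromorphic function on the corresponding part of~$\Sigma$. That part contains the connected set
$$
\{(y,t\xi):\ 1<t\le2,\ y_n=1/t,\ y\in B\setminus\Xi\},
$$
whose closure contains both $(\xi,\xi)$ and $(x,2\xi)$. The projection of $\Sigma$ to the $y$-space is a submersion, so $\Sigma\cap\{y\in B\}$ is locally connected at $(x,2\xi)$. We conclude that
\begin{equation}\label{zero}
LE=0\quad\text{on }\Sigma\cap\{y\in B\}\text{ near }(x,2\xi).
\end{equation}

Since $x\in S$, the germs $\gamma_j$ at $x$ belong to $G$ by~($*$). We may assume that $\gamma_2=\gamma$. Represent them by matrices in $\mathrm{SU}(n,1)$. Put $Y=(y,1)$, $Z=(z,1)$ and $\langle Y,Z\rangle=Y_{n+1}\conj{Z}_{n+1}-\sum_{i\le n}Y_i\conj{Z}_i$. Then \eqref{sheets} reads
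$$
E=\sum_{j\ge2}f_j^{-(n+1)}+\text{holomorphic},\qquad f_j=\langle\gamma_jY,Z\rangle,\quad f_1=\rho .
$$
At $(x,2\xi)$ we have $f_1=f_2=0$, while $h:=\langle\gamma^2Y,Z\rangle\ne0$. The vectors $Y,\gamma Y$ are independent there. So are $Z,\gamma^{-1}Z$, because $\langle\gamma Y,Z\rangle=0$ and $\langle\gamma Y,\gamma^{-1}Z\rangle=h\ne0$. Hence, near this point, $\mathcal C=\{f_1=f_2=0\}$ is a connected complex manifold of codimension two that projects submersively to both factors.

We claim that no $f_j$ with $j\ge3$ vanishes identically on~$\mathcal C$. If one does, then $\gamma_jY$ lies in the span of $Y$ and $\gamma Y$ for an open set of~$Y$. This is an algebraic condition, so
$$
\gamma_jY=a(Y)\,Y+b(Y)\,\gamma Y
$$
whenever $Y$ and $\gamma Y$ are independent, with rational functions $a$ and~$b$. On $\mathcal C$ we obtain
$$
0=\langle Y,Z\rangle=\langle\gamma_jY,\gamma_jZ\rangle=a(Y)\,\conj{b(Z)}\,\langle\gamma^{-1}Y,Z\rangle .
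$$
The last factor is not identically zero on $\mathcal C$, since $\gamma^{-1}Y,Y,\gamma Y$ are independent. Therefore $a\equiv0$ or $b\equiv0$. This means that $\gamma_j=\gamma$ or $\gamma_j=\id$ in $G$, a contradiction.

So there is a point of $\mathcal C$ close to $(x,2\xi)$ at which $y\in B$, $h\ne0$, and $f_j\ne0$ for all $j\ge3$. Near this point
$$
LE=(n+1)(n+2)\,\frac{\Theta}{f_2^{\,n+3}}+O\bigl(f_2^{-(n+2)}\bigr),\qquad
\Theta=\sum_{i,j}(\delta_{ij}-y_is_j)\frac{\p f_2}{\p y_i}\frac{\p f_2}{\p s_j}.
$$
Write $\gamma Y=\lambda\,(\gamma y,1)$. Then $\p f_2/\p s_j=-\lambda\,(\gamma y)_j$, and $(\gamma y)\cdot s=1$ on~$\mathcal C$. Since $f_2$ is affine in $y$, we find that on $\mathcal C$
$$
\Theta=-\lambda\sum_i(\gamma y-y)_i\frac{\p f_2}{\p y_i}=-\lambda f_2(\gamma y,s)=-h\ne0 .
$$
Thus $LE|_\Sigma$ has a pole of order $n+3$ along $\mathcal C$, contrary to~\eqref{zero}.
\end{proof}

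\pt{9}
It remains to find a crossing. We use {\it Siegel coordinates}. These are projective coordinates $(v,w)\in\C^{n-1}\times\C$ in which $B=\{\Re w>|v|^2\}$ and a prescribed point of $S$, denoted by $\infty$, is at infinity. They preserve convexity of subsets of $\conj B\setminus\{\infty\}$. Put $\HH=S\setminus\{\infty\}$. The group $G$ contains the dilations $d_\lambda(v,w)=(\lambda v,\lambda^2w)$ and the Heisenberg translations, which act transitively on~$\HH$.

A hyperplane that misses $\infty$ has the form $\Pi=\{w=2a\cdot v+b\}$. If it meets $B$, put
$$
Q(\Pi)=\{(v,w)\in\conj B\setminus\{\infty\}:\ 2a\cdot v+b-w\in[0,+\infty)\}.
$$
The $v$-projection of this compact set is the ball $|v-\bar a|^2\le|a|^2+\Re b$. A Heisenberg translation and a dilation take $\Pi$ to $\{w=\frac13\}$ and $Q(\Pi)$ to $\{w\in[0,\frac13]\}$. Under the Cayley transform, with $\zeta_n=(1-w)/(1+w)$, these become $\Pi_0$ and~$Q_0$. So in the definition of a crossing we may replace $(\Pi_0,Q_0)$ by any pair $(\Pi,Q(\Pi))$.

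\begin{lem}\label{cross}
If $\Omega$ is not biholomorphic to $B/\Z_m$ for any $m\ge1$, then there is a crossing.
\end{lem}

\begin{proof}
{\it Case A: some patch $\Phi$ is defined on all of $\conj B$.} Let $\Gamma=\{\gamma\in G:\Phi\circ\gamma=\Phi\}$. By~($*$), this group acts freely on $S$ and its orbits there are the fibres of~$\Phi$. So $\Gamma$ is finite, and we may assume that $\Gamma\subset\mathrm U(n)$. The map $\Phi:B\to\Omega$ is proper. The induced map $B/\Gamma\to\Omega$ is finite and has degree one, as one sees near the boundary. It is biholomorphic because $\Omega$ is normal.

By assumption $\Gamma$ contains a non-scalar element~$\gamma$. Choose $x\in S$ which is not an eigenvector of $\gamma$, and let $\ell$ be the complex line through $x$ and~$\gamma x$. If $\gamma^2x\in\ell$, then $\ell$ is $\gamma$-invariant and contains the barycentre of the $\gamma$-orbit of~$x$. The barycentre is $0$, since $\gamma$ has no fixed points on~$S$. Then $x$ is an eigenvector, which is false. So some hyperplane contains $\ell$ and misses $\gamma^2x$. It meets $B$, and an element of $G$ takes it to~$\Pi_0$. This gives a crossing.

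\smallskip
{\it Case B: Case A does not hold, but some patch $\Phi$ is defined on $\conj B\setminus\{\infty\}$ for a suitable choice of $\infty\in S$.} No patch whose domain contains $\infty$ can match~$\Phi$. Hence every $\gamma\in G$ for which $\Phi\circ\gamma$ matches $\Phi$ fixes~$\infty$. These elements form a group~$\Gamma$. By~($*$), it acts freely on $\HH$ and its orbits there are the fibres of~$\Phi$.

The open set $\Phi(\HH)\subset M$ is closed. Indeed, let $\Psi$ be a patch whose image meets $\Phi(\HH)$. Then some $\Psi\circ\gamma$ matches $\Phi$, so its domain omits $\infty$, and the image of $\Psi$ is contained in that of~$\Phi$. Thus $\HH/\Gamma$ is compact. Since the coordinate $v$ is unbounded on $\HH$, there are $\gamma\in\Gamma$ and $x\in\HH$ with $v(\gamma x)\ne v(x)$.

The projective line $\ell$ through $x$ and $\gamma x$ misses~$\infty$. Suppose that $\gamma^2x\in\ell$. Then $\gamma$ preserves the closed disc $\ell\cap\conj B$ and has a fixed point in it. This point is not on $\HH$, so it lies in~$B$. But then $\gamma$ fixes the geodesic through this point and $\infty$, and hence its other endpoint, which lies on~$\HH$. This is impossible. So some hyperplane $\Pi\supset\ell$ misses both $\infty$ and $\gamma^2x$, and we have a crossing.

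\smallskip
{\it Case C: no patch is defined on the complement of a point in $\conj B$.} We proceed in three steps.

{\it Step 1: a maximal half-space.} Take a patch $\Phi_0$ and choose $\infty$ in its domain. This domain contains
$$
H_c=\{(v,w)\in\conj B\setminus\{\infty\}:\Re v_1>c\}
$$
for large~$c$. Let $c_*$ be the infimum of those $c$ for which some patch on $H_c$ matches~$\Phi_0$. These patches agree with each other. So $c_*>-\infty$, and we obtain a patch $\Phi$ on~$H_{c_*}$. Call a point of $S$ {\it regular\/} if it lies in the domain of a patch that matches~$\Phi$. The point $\infty$ is regular. We claim that some point of $\HH\cap\{\Re v_1=c_*\}$ is not.

Suppose otherwise. Cover the compact set $(\HH\cap\{\Re v_1=c_*\})\cup\{\infty\}$ by the relative interiors of finitely many compact sets $U_i'$, each contained in the domain of a patch that matches~$\Phi$. Two of these patches agree if $U'_i\cap U'_j$ meets the closure of~$H_{c_*}$. Otherwise $U'_i\cap U'_j$ misses $H_{c_*-\eps}$ for small~$\eps$. Hence, for small $\eps$, the patches extend $\Phi$ to $H_{c_*-\eps}\setminus\mathcal K$, where $\mathcal K$ is a compact convex subset of $B\cap\{\Re v_1\le c_*\}$.

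Each half-plane $\{v=\mathrm{const}\}$ meets $\mathcal K$ in a compact set, which is empty for $\Re v_1>c_*$. By the Hartogs lemma (the Cauchy integral in $w$), $\Phi$ extends holomorphically over $\mathcal K\cap H_{c_*-\eps}$ as a map to $\C^N$, hence to~$X$. The set of those $v$ whose open half-plane is mapped into $\Omega$ is non-empty and open. It is also closed, because a non-constant holomorphic disc in $\conj\Omega$ cannot touch $M$ at an interior point. So $\Phi$ extends to a patch on $H_{c_*-\eps}$. This contradicts the choice of $c_*$ and proves the claim.

After a Heisenberg translation we may assume that $c_*=0$ and that the point $0$ is not regular. The half-space $H=H_0$ is invariant under dilations.

{\it Step 2: recurrence.} Let $x\in H\cap\HH$ be the point with $v=(2,0,\dots,0)$ and $w=4$. Choose $r_j\to0$ such that the patches $\Phi_j=\Phi\circ d_{r_j}$ on $H$ have convergent values $\Phi_j(x)\in M$. Write the limit as $\Psi(x_*)$ for a patch $\Psi:V\to\conj\Omega$. By~($*$), for large $j$ the patch $\Phi_j$ matches $\Psi\circ g_j$, where $g_j\in G$ and $g_jx\to x_*$.

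We claim that $(g_j)$ has a convergent subsequence. If not, the Cartan decomposition of $G$ gives a subsequence and points $p_+,p_-\in S$ such that $g_j\to p_+$ locally uniformly on $\conj B\setminus\{p_-\}$ and $g_j^{-1}\to p_-$ locally uniformly on $\conj B\setminus\{p_+\}$.

Suppose that $p_-\in H$. Then each compact subset of $\conj B\setminus\{p_+\}$ lies in $g_jH$ for large~$j$. The patches $\Phi_j\circ g_j^{-1}$ on $g_jH$ match $\Psi$, and therefore match each other for large~$j$. They define a patch on $\conj B\setminus\{p_+\}$, which is excluded in Case~C.

Suppose that $p_-\notin H$. Then $p_+=\lim g_jx=x_*\in V$. The patches $\Psi\circ g_j\circ d_{r_j}^{-1}$ match~$\Phi$. If $p_-\ne0$, their domains contain $0$ for large $j$, so $0$ is regular. If $p_-=0$, then for each $y\in H$ we have $d_{r_j}^{-1}y\to\infty\ne p_-$. Hence $\Phi(y)=\Psi(g_jd_{r_j}^{-1}y)\to\Psi(x_*)$, and $\Phi$ is constant. Both conclusions are false, and the claim follows.

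So we may assume that $g_j$ converges in~$G$. For $j\gg i\gg1$, the number $\lambda=r_j/r_i$ is as small as we like, and $h=g_j^{-1}g_i$ is as close to the identity as we like. Near $x$ we have $\Phi_j\circ h=\Psi\circ g_i=\Phi_i$. In other words,
$$
\Phi_i\circ\gamma=\Phi_i\ \text{ near }x,\qquad \gamma:=d_\lambda\circ h .
$$

{\it Step 3: the hyperplane.} All asymptotics below are as $\lambda\to0$ and $h\to\id$. Write $hx=(v',w')$, so that $v'_1\to2$ and $w'\to4$. The hyperplane $\Pi=\{w=2av_1+b\}$ passes through $x$ and through $\gamma x=(\lambda v',\lambda^2w')$ if
$$
a=\frac{4-\lambda^2w'}{4-2\lambda v_1'}=1+O(\lambda),\qquad b=4-4a=-4\lambda+o(\lambda).
$$
We have $(\Im a)^2+\Re b<0$, that is, $|a|^2+\Re b<(\Re a)^2$. Hence $Q(\Pi)\subset H$.

Finally, $h\gamma x\to0$. So at $\gamma^2x=d_\lambda(h\gamma x)$ both $v_1$ and $w$ are $o(\lambda)$, and
$$
w-2av_1-b=4\lambda+o(\lambda)\ne0 .
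$$
Thus $\gamma^2x\notin\Pi$, and $\Phi_i$, $x$, $\gamma$ form a crossing.
\end{proof}

\pt{10}
We can now put the pieces together.

\begin{proof}[Proof of the theorem]
If $M$ is not spherical, then (i) holds by Lemma~\ref{local}. In particular $R\not\equiv-n$, so $\Omega$ is not the ball. If $M$ is spherical and $\Omega$ is not the ball, then Lemma~\ref{cross} provides a crossing. Lemma~\ref{pole} shows that $\mu\not\equiv0$, and (ii) follows from Lemma~\ref{mass}. The remaining case is~(iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The quotients $B/\Z_m$ with $m\ge2$ are singular, so the theorem applies. The condition $R+n=o(\delta^{n+2})$ rules out (i) and~(ii). Suppose that it holds only on an open piece of a real analytic boundary. That piece consists of umbilic points by Lemma~\ref{local}, so the connected hypersurface $M$ is spherical. Then (ii) is ruled out as well. The domain~\eqref{BS} falls under (ii), so it satisfies $R+n=O(\delta^{n+2})$ and is not the ball.
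\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
If $R$ is constant, then $R\equiv-n$. By the theorem, $\Omega$ is biholomorphic to $B/\Z_m$ for some $m\ge1$. The pull-back of its kernel to $B$ is
$$
c_0\sum_{\omega^m=1}\omega^n\,(1-\omega\, y\cdot s)^{-(n+1)} .
$$
So the function $u$ of paragraph~4 is an analytic function of $\rho$ near $\rho=0$. It satisfies $u=O(\rho^{n+1})$ and $\Delta_gu=0$. By~\eqref{ind}, it cannot have a non-zero leading term $a\rho^l$ with $l>n$. Hence $u\equiv0$, and the Bergman metric is Einstein. By \cite[Thm.~1.4]{EXX}, the quotient of $B$ by a non-trivial finite abelian unitary group acting freely on $S$ does not have this property. So $m=1$.
\end{proof}

\begin{rem}
For the quotients $B/\Z_m$ excluded from the theorem, \eqref{expansion} shows that $\mu$ is a nowhere zero function times the number
$$
\sum_{\omega^m=1,\ \omega\ne1}\frac{\omega^n\,(n+1+2\omega)}{(1-\omega)^{n+2}} .
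$$
We have not determined whether this number vanishes for some $m,n\ge2$. If it never does, the exclusion is unnecessary. We also make no claim about the Ramadanov conjecture itself for $n\ge3$.
\end{rem}

\end{document}
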